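\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Homology of groups of invertible elements]{Homology of groups of invertible elements in $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a unital $C^*$-algebra whose irreducible representations all have dimension at least $d$, and let $X_n(A)$ be the homotopy fibre of $B\GL_n(A)^\delta\to B\GL_n(A)$. Then $H_i(X_\infty(A),X_n(A))=0$ for $i\le nd$, whatever the stable rank of $A$, and this range is optimal. It follows that if $A$ is $K$-stable and has no finite-dimensional representations, in particular if $A$ is $\mathcal Z$-stable, then the discrete group $\GL_1(A)$ has the same homology as $\GL(A)$, and its plus construction yields the algebraic $K$-groups $K_i(A)$ for all $i\ge1$.
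\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be a unital complex Banach algebra and let $\GL(A)=\bigcup_n\GL_n(A)$. For a topological group $G$, we write $G^\delta$ for $G$ with the discrete topology. The algebraic $K$-groups $K_i(A)$, $i\ge1$, are the homotopy groups of the plus construction of $B\GL(A)^\delta$, so their definition involves matrices of all sizes. The basic problem of non-stable algebraic $K$-theory is whether matrices can be dispensed with. In homological terms, one asks when
\begin{equation}\label{alg}
H_i\bigl(\GL_1(A)^\delta\bigr)\to H_i\bigl(\GL(A)^\delta\bigr)\quad\text{is bijective for all } i\ge0.
\end{equation}

The stability theorems of van der Kallen \cite{vdK} and of Nesterenko and Suslin \cite{NS} compare the $i$th homology groups of $\GL_n(A)^\delta$ and $\GL(A)^\delta$ when $n$ is large relative to both $i$ and the stable rank of $A$. Results for $n=1$ have therefore relied on $A$ being, in some sense, already a large matrix algebra. Thus de la Harpe and McDuff \cite{HM} proved that $\GL_1(A)^\delta$ is acyclic for properly infinite von Neumann algebras, Higson \cite{Hig} studied stable $C^*$-algebras and Calkin algebras, and Khanh \cite{Kha} recently proved that the unit group of the Leavitt algebra $L_{\mathbb F_2}(1,2)$ is acyclic. We have not found a conjectured general answer in print. As far as we know, \eqref{alg} was undecided even for the Jiang--Su algebra $\mathcal Z$, whose only idempotents are $0$ and $1$.

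Two obstructions must be taken into account. A finite-dimensional representation of $A$ always makes \eqref{alg} fail (Example \ref{sharp}). The second obstruction is topological: one should require that
\begin{equation}\label{top}
\pi_k\bigl(\GL_1(A)\bigr)\to\varinjlim_n\pi_k\bigl(\GL_n(A)\bigr)\quad\text{is bijective for all } k\ge0.
\end{equation}
This holds for the $K$-stable $C^*$-algebras of Thomsen \cite{Tho}, which include all $\mathcal Z$-stable ones \cite{Jia,Hua}, but it can fail for simple $C^*$-algebras \cite{Tom}. To separate the two obstructions, we work with the homotopy fibre $X_n(A)$ of $B\GL_n(A)^\delta\to B\GL_n(A)$. Such fibres were studied by Thurston \cite{Thu} and Milnor \cite{Mil}, and $X_\infty(A)$ underlies Karoubi's relative $K$-theory \cite{Kar}.

We show that for $C^*$-algebras there are no further obstructions. If all irreducible representations of $A$ have dimension at least $d$, then
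\[
H_i\bigl(X_\infty(A),X_n(A)\bigr)=0\quad\forall i\le nd
\]
(Theorem \ref{mt} and Corollary \ref{cstar}). If $A$ has no finite-dimensional representations, then \eqref{top} implies \eqref{alg}, together with the corresponding statement for plus constructions (Corollaries \ref{plus} and \ref{iff}). No assumption on the stable rank is made. For $A=\C$ the range is that of \cite{NS}. For Lie algebras of matrices, stability without a stable rank condition is due to Loday and Quillen \cite{LQ}.

Stability theorems are usually deduced from the connectivity of a complex of unimodular vectors, which is not available here. Instead, we use the absence of small quotients to write $1=\sum_k a_kx_k^2b_k$, where each $x_k$ has $d$ orthogonal copies in $A$, and we pass from $A$ to $M_n(A)$ by adjoining one $x_k$ at a time. The main tool is a way of cutting chains of $X_n(A)$ along a partition of unity, in the spirit of Thurston's fragmentation for diffeomorphism groups \cite{Thu}.

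Section \ref{s2} proves the main theorem for a class of Banach algebras. Section \ref{s3} gives examples and identifies the $C^*$-algebras in this class. Section \ref{s4} contains the applications to algebraic $K$-theory. Our arguments use that $\GL_1(A)$ is open in $A$, and they do not cover unitary groups.

\section{Main theorem}\label{s2}

Homology has integer coefficients unless others are indicated, and $C(X)$ denotes the chain complex of a simplicial set $X$.

For a Banach algebra $E$, let $G(E)$ be the group of invertible elements of the form $1+a$, $a\in E$, in the unitization of $E$, and let $G(E)^0$ be its identity component. If $E$ is a closed subalgebra of a unital Banach algebra $R$, we regard $G(E)$ as a subgroup of $\GL_1(R)$. Let $S(E)$ be the singular chain complex of $G(E)$, and let $X(E)$ be the simplicial set of singular simplices of $G(E)$ modulo left translations. Put $X_n(A)=X(M_n(A))$ and $X_\infty(A)=\bigcup_nX_n(A)$.

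The constant simplices form a subgroup of the singular simplicial group of $G(E)$. The standard fibration associated with a subgroup (cf.\ \cite{May}) takes the following form.

\begin{proposition}\label{fib}
There is a natural homotopy fibre sequence
\[
X(E)\to BG(E)^\delta\to BG(E).
\]
The same holds with $G(E)^0$ in place of $G(E)$.
\end{proposition}

\begin{remark}\label{rem}
(a) If $E'$ and $E''$ are closed subalgebras of $E$, then $X(E')$ and $X(E'')$ are subcomplexes of $X(E)$ with intersection $X(E'\cap E'')$. If $E'$ is a left ideal, then $\sigma\colon\Delta^p\to G(E)$ represents a simplex of $X(E')$ if and only if $\sigma(t)-\sigma(s)\in E'$ for all $s,t$.

(b) For a right $G(E)$-module $M$, the complex $M\otimes_{G(E)}S(E)$ computes the homology $H_*(X(E);M)$ with local coefficients. For subalgebras of $R$ we will use the group ring $\Lambda=\Z[K_1(R)]$. Local coefficients are needed only in Section \ref{s4}. Recall that $[1+uv]=[1+vu]$ in $K_1(R)$ for rectangular matrices $u,v$ with $1+uv$ invertible.

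(c) The cross product and the multiplication of $G(E)$ make $C(X(E))$ a right differential graded module over $S(E)$. Let $z\in G(E)^0$. Multiplying by a path from $1$ to $z^{-1}$, we see that right translation by $z^{-1}$ is chain homotopic to the identity. Hence conjugation by $z$ induces the identity on $H_*(X(E))$. In the same way, it induces multiplication by $[z]$ on $H_*(X(E);\Lambda)$.

(d) For $a\in E$, let $\gamma(a)\in H_1(X(E))$ be the class of $s\mapsto e^{sa}$. If $ab=ba$, then $\gamma(a+b)=\gamma(a)+\gamma(b)$, as one sees by exponentiating the affine triangle with vertices $0$, $a$, $a+b$.
\end{remark}

Our first lemma is the fragmentation principle.

\begin{lemma}\label{frag}
Let $E_0,\dots,E_d$ be closed left ideals of a Banach algebra $E$. Let $P_0,\dots,P_d$ be bounded linear mappings on $E$ such that $\sum_jP_j=\mathrm{id}$, $P_j(ab)=aP_j(b)$ for all $a,b\in E$, and $P_j(E)\subseteq E_l$ for $l\ne j$. Then, for every $G(E)$-module $M$,
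\[
H_i\Bigl(X(E),\bigcup_jX(E_j);M\Bigr)=0\quad\forall i\le d.
\]
The same is true with left and right interchanged.
\end{lemma}

\begin{proof}
Let $N_l\subseteq S(E)$ be spanned by the simplices $\sigma$ with $\sigma(t)-\sigma(s)\in E_l$ for all $s,t$, and let $N=\sum_lN_l$. We must compute the homology of $M\otimes_{G(E)}(S(E)/N)$. Call $\sigma$ \emph{small} if $\|\sigma(s)^{-1}\sigma(t)-1\|\sum_j\|P_j\|<1$ for all $s,t$. Barycentric subdivision and its homotopy to the identity commute with left translations and preserve $N$. So every class is represented by a relative cycle made of small simplices.

For a small $p$-simplex $\sigma$, define $F_\sigma$ on $(\Delta^p)^{d+1}$ by
\[
F_\sigma(t_0,\dots,t_d)=1+\sum_{j}P_j\bigl(\sigma(t_j)-1\bigr).
\]
The assumptions give $F_{g\sigma}=gF_\sigma$ for $g\in G(E)$. Translating a vertex of $\sigma$ to $1$, we see that $F_\sigma$ takes values in $G(E)$. The construction is compatible with faces, $F_\sigma$ restricts to $\sigma$ on the diagonal, and
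\begin{equation}\label{diff}
F_\sigma(t_0,\dots,t_d)-F_\sigma(s_0,\dots,s_d)=\sum_jP_j\bigl(\sigma(t_j)-\sigma(s_j)\bigr).
\end{equation}

By the Eilenberg--Zilber theorem, the Alexander--Whitney map followed by the cross product is naturally homotopic to the identity on the chains of a product of $d+1$ spaces. Apply this composite and this homotopy to the diagonal simplex of $(\Delta^p)^{d+1}$, and push the results forward by $F_\sigma$. We obtain chains $\Phi\sigma$ and $h\sigma$, depending equivariantly on $\sigma$, such that
\[
\sigma-\Phi\sigma=\partial h\sigma+h\partial\sigma.
\]
Every $P_j$ preserves $E_l$, because $P_l=\mathrm{id}-\sum_{j\ne l}P_j$. So \eqref{diff} shows that $h\sigma\in N_l$ whenever $\sigma\in N_l$. Further, $\Phi\sigma$ is the image of a sum of cross products of $d+1$ faces of $\Delta^p$ whose dimensions add up to $p$. If $p\le d$, then in each product some factor, say the $l$th, is a point, and by \eqref{diff} the image of that product lies in $N_l$. Thus $\Phi\sigma\in N$ for $p\le d$, which proves the first assertion.

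The second follows by applying the first to $E^{\mathrm{op}}$, since inversion is an isomorphism $G(E)\to G(E^{\mathrm{op}})$.
\end{proof}

From now on, $R$ is a unital Banach algebra. The next lemma asserts the vanishing of a cross effect in the sense of Eilenberg and Mac Lane \cite{EM}.

\begin{lemma}\label{cross}
Let $L$ be a closed left ideal of $R$, and let $u_1,\dots,u_m\in R$ satisfy $Lu_j=0$. For $T\subseteq\{1,\dots,m\}$, let $\theta_T$ be the endomorphism $a\mapsto(1+\sum_{j\in T}u_j)a$ of $L$. Then
\[
\sum_T(-1)^{|T|}(\theta_T)_*=0
\]
on $H_i(X(L))$ and on $H_i(X(L);\Lambda)$ for all $i<m$.
\end{lemma}

\begin{proof}
Equip $E=L\oplus L^m$ with the product $(a,v)(a',v')=(aa',va')$. We have homomorphisms
\[
\iota\colon L\to E,\ \ \iota(a)=(a,a,\dots,a),\qquad \mu\colon E\to L,\ \ \mu(a,v)=a+\sum_ju_jv_j,
\]
and commuting idempotent endomorphisms $\varepsilon_j$ of $E$, where $\varepsilon_j$ replaces $v_j$ by $0$. Let $1+(a,v)$ act on $\Lambda$ through $[1+a]$. By Remark \ref{rem}(b), applied to the row $(1,u_1,\dots,u_m)$ and the column $(a,v)$, this class equals $[1+\mu(a,v)]$. So all these homomorphisms respect the coefficients.

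Each $E_j=\varepsilon_j(E)$ is a closed right ideal. Let $P_1$ be the projection onto the coordinates $a$ and $v_1$, and let $P_j$, $j\ge2$, be the projection onto $v_j$. By Lemma \ref{frag}, the pair $(X(E),\bigcup_jX(E_j))$ has no homology in degrees less than $m$. The chain map $\prod_j(1-(\varepsilon_j)_*)$ vanishes on the chains of every $X(E_j)$, so it induces zero in these degrees. Composing it with $\iota_*$ and $\mu_*$ gives the sum in the statement.
\end{proof}

Let $\Omega$ be a compact Hausdorff space, and suppose we are given a continuous unital homomorphism $C(\Omega)\to R$, which we omit from the notation. For a closed set $K\subseteq\Omega$, let $I_K$ consist of the functions vanishing on a neighbourhood of $K$, and put
\[
L[K]=\{a\in R: aI_K=0\},\qquad B[K]=\{a\in R: aI_K=I_Ka=0\}.
\]
These are a closed left ideal and a closed subalgebra, respectively. For an open set $U\subseteq\Omega$, define
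\[
\cY(U)=\bigcup_{K\subseteq U}X(L[K]),\qquad \cX(U)=\bigcup_{K\subseteq U}X(B[K]).
\]
Since $I_{K\cap K'}=I_K+I_{K'}$, each of $L$, $B$, $\cY$, $\cX$ preserves finite intersections, and $L[K]B[K']=0$ if $K\cap K'=\emptyset$.

Part (i) of the following lemma plays the role of the comparison between affine and linear groups in \cite{Qui,NS}.

\begin{lemma}\label{glue}
Let $U\subseteq\Omega$ be open, and let $Z_0,\dots,Z_d\subseteq\Omega$ be pairwise disjoint closed sets.
\begin{enumerate}
\item[\rm(i)] The inclusion $\cX(U)\subseteq\cY(U)$ is a homology isomorphism.
\item[\rm(ii)] $H_i(\cY(U),\bigcup_j\cY(U\setminus Z_j))=0$ for $i\le d$, with coefficients in $\Z$ or in $\Lambda$.
\item[\rm(iii)] $H_i(\cX(U),\bigcup_j\cX(U\setminus Z_j))=0$ for $i\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Given a compact $K\subseteq U$, choose a continuous $q\colon\Omega\to[0,1]$ which equals $1$ near $K$ and has support $K'\subseteq U$. For $t\ge0$, consider the endomorphism $\theta_t(a)=(q+t(1-q))a$ of $L[K]$. Then $\theta_0$ maps $L[K]$ into $B[K']$ and fixes $B[K]$ pointwise. This proves injectivity.

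For $t>0$, the map $\theta_t$ is conjugation by $1+(t^{-1}-1)q\in G(L[K'])^0$. So it induces the same map $H_i(X(L[K]))\to H_i(X(L[K']))$ as the inclusion. Apply Lemma \ref{cross} with $m=i+1$, $u_1=q-1$, and $u_j=1-q$ for $j\ge2$. Then $\theta_{\{1\}}=\theta_0$, while every other $\theta_T$ equals some $\theta_t$ with $t>0$. As the signs add up to zero, $\theta_0$ also induces the same map as the inclusion. This proves surjectivity.

(ii) A relative cycle lies in some $X(L[K])$, $K\subseteq U$, and has its boundary in $\bigcup_lX(L[K_l])$ for some compact sets $K_l\subseteq K\setminus Z_l$. Choose $p_0,\dots,p_d\in C(\Omega)$ with sum $1$ such that $p_j$ vanishes near $Z_l$ for $l\ne j$. Enlarge $K_l$ so that it contains $K\cap\supp p_j$ for all $j\ne l$. Now Lemma \ref{frag} applies to $E=L[K]$, $E_l=L[K_l]$, and $P_j(a)=ap_j$.

(iii) By (i) and the Mayer--Vietoris sequence, $\bigcup_j\cX(U\setminus Z_j)\subseteq\bigcup_j\cY(U\setminus Z_j)$ is a homology isomorphism. So (iii) follows from (i) and (ii).
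\end{proof}

Write $CM_d=C_0((0,1])\otimes M_d(\C)$, and let $\cF$ be the set of functions in $C_0((0,1])$ whose support is a compact subset of $(\frac12,1]$.

Suppose that $\Omega$ contains pairwise disjoint open sets $J_0,\dots,J_d$, each identified with $(0,1]$. Let $V_j$ and $Z_j$ be the copies of $(\frac12,1]$ and $[\frac12,1]$ in $J_j$. Suppose also that we have a continuous homomorphism
\[
CM_{d+1}\to R,\qquad f\otimes e_{jl}\mapsto f_{jl}\quad(0\le j,l\le d),
\]
such that $f_{jj}$ is the image in $R$ of the function equal to $f$ on $J_j$ and to $0$ elsewhere. In this situation, the piece $V_0$ can be removed.

\begin{lemma}\label{absorb}
If $U\subseteq\Omega$ is an open set such that $U\cap Z_0=V_0$ and $V_1,\dots,V_d\subseteq U$, then $H_i(\cX(U),\cX(U\setminus Z_0))=0$ for all $i\le d$.
\end{lemma}

\begin{proof}
For an open set $W$, let $T_l(W)=C(\cX(W))/\sum_{j\le l}C(\cX(W\setminus Z_j))$. For $1\le l\le d$ there is an exact sequence
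\[
0\to T_{l-1}(U\setminus Z_l)\to T_{l-1}(U)\to T_l(U)\to0.
\]
We claim that the first map is zero on homology. It will follow that $H_i(T_0(U))$ embeds into $H_i(T_d(U))$, which vanishes for $i\le d$ by Lemma \ref{glue}(iii).

A cycle of $T_{l-1}(U\setminus Z_l)$ is represented by a chain $x$ of $X(B[K])$, where $K\subseteq U\setminus Z_l$ is compact. The set $K_0=K\setminus Z_0=K\setminus V_0$ is compact, and
\[
\partial x=y+y',\qquad y\in C(X(B[K_0])),\quad y'\in N:=\sum_{0<j<l}C(\cX(U\setminus Z_j)).
\]
Note that $\partial y=-\partial y'\in N$.

Choose $g,f,h\in\cF$ such that $g=1$ near $K\cap Z_0$, $fg=g$, and $hf=f$. Let $D\subseteq V_0\cup V_l$ be the union of the copies of $\supp h$ in $J_0$ and $J_l$. Put
\[
a=\tfrac\pi2(f_{l0}-f_{0l})\in B[D],\qquad r=e^a.
\]
Then $rg_{00}=g_{l0}$ and $g_{00}r^{-1}=g_{0l}$. Take $k\in C(\Omega)$ equal to $1$ near $K_0$ and to $0$ near $Z_0\cup Z_l$. Since $g_{00}+k$ acts as a unit on $B[K]$ and $rk=k=kr^{-1}$, we have
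\[
rbr^{-1}=(g_{l0}+k)\,b\,(g_{0l}+k)\in B[K_0\cup(D\cap V_l)]\quad\forall b\in B[K].
\]
The chain $xr^{-1}$ is the conjugate of $x$ by $r$, so it belongs to $C(\cX(U\setminus Z_0))$.

The element $\exp(\pi\sqrt{-1}\,h_{ll})\in G(B[D])^0$ conjugates $a$ to $-a$. By Remark \ref{rem}(c) and (d), it follows that $\gamma(-a)=\gamma(-a/2)+\gamma(a/2)=0$ in $H_1(X(B[D]))$. Let $\rho\in S(B[D])$ be the path $s\mapsto e^{-sa}$. We have just seen that there is a $2$-chain $c\in S(B[D])$ such that $\rho-\partial c$ is a linear combination of chains $w\tau-\tau$, with $w\in G(B[D])$ and $\tau\in S(B[D])$. As $D\cap K_0=\emptyset$, every such $w$ commutes with $B[K_0]$, and hence $yw=y$. Therefore $y\rho=y\,\partial c$.

Both $C(\cX(U))$ and $N$ are stable under right multiplication by $S(B[D])$, because $D\subseteq U\setminus Z_j$ for $0<j<l$. Modulo $N$ we thus have
\[
\partial(x\rho)\equiv y\,\partial c\pm(xr^{-1}-x),\qquad \partial(yc)\equiv\pm y\,\partial c.
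\]
So $x$ is a boundary in $T_{l-1}(U)$, as claimed.
\end{proof}

We say that a unital Banach algebra $A$ has \emph{property} $(\mathrm D_d)$ if the ranges of all continuous homomorphisms $CM_d\to A$ generate $A$ as an ideal. In that case there are such homomorphisms $\varphi_1,\dots,\varphi_r$, a function $f\in\cF$, and $a_k,b_k\in A$ with
\begin{equation}\label{one}
1=\sum_{k=1}^ra_kx_k^2b_k,\qquad x_k=\varphi_k(f\otimes e_{11}).
\end{equation}
Indeed, write $1=\sum_ka_k\varphi_k(f_k\otimes e_{j_kl_k})b_k$. The sum remains invertible under small perturbations, so we may assume that the $f_k$ have compact support and, after reparametrizing $(0,1]$, that they lie in $\cF$. Now choose $f\in\cF$ with $ff_k=f_k$ for all $k$, and use $f_k\otimes e_{jl}=(f_k\otimes e_{j1})(f\otimes e_{11})^2(f\otimes e_{1l})$.

\begin{theorem}\label{mt}
Let $A$ be a unital complex Banach algebra with property $(\mathrm D_d)$, and let $n\ge1$. Then
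\[
H_i\bigl(X_\infty(A),X_n(A)\bigr)=0\quad\forall i\le nd.
\]
\end{theorem}

\begin{proof}
Since $M_n(A)$ has property $(\mathrm D_{nd})$, it suffices to show that $H_i(X_\infty(A),X_1(A))=0$ for $i\le d$. Fix such an $i$. We first adjoin finitely many pieces to $A$, and then fit a full matrix algebra into the result.

Let $\psi_1,\dots,\psi_m\colon CM_d\to A$ be any continuous homomorphisms. Let $R=M_{m+1}(A)$, with rows and columns indexed by $0,\dots,m$. For $0\le k\le m$ and $g\in\cF$, put
\[
q_{k,g}=\diag\bigl(1,\psi_1(g\otimes e_{11}),\dots,\psi_k(g\otimes e_{11}),0,\dots,0\bigr),
\]
\[
W_k=\bigcup_{g\in\cF}X\bigl(\{b\in R:q_{k,g}b=b=bq_{k,g}\}\bigr).
\]
Thus $W_0=X_1(A)$. We claim that
\begin{equation}\label{W}
H_i(W_m,W_0)=0.
\end{equation}

Fix $k\ge1$. Let $\Sigma$ be the one-point compactification of $d$ disjoint copies $J_1,\dots,J_d$ of $(0,1]$. Let $\Omega$ be the disjoint union of $\Sigma$ and $m$ copies $\Omega_1,\dots,\Omega_m$ of $[0,1]$. We map $C(\Omega)$ to diagonal matrices in $R$. In the $0$th entry we use the unital extension to $C(\Sigma)$ of the restriction of $\psi_k$ to the diagonal of $CM_d$. In the $s$th entry, $s\ge1$, we use the unital extension to $C(\Omega_s)$ of $g\mapsto\psi_s(g\otimes e_{11})$. Let $J_0=(0,1]\subseteq\Omega_k$.

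Set $(j',j'')=(j,0)$ for $1\le j\le d$, and $(0',0'')=(1,k)$. For $g\in C_0((0,1])$, let $g_{jl}\in R$ have the entry $\psi_k(g\otimes e_{j'l'})$ in position $(j'',l'')$ and zeros elsewhere. This defines a homomorphism $CM_{d+1}\to R$ as required in Lemma \ref{absorb}. If $U$ is the union of $\Sigma$ and the copies of $(\frac12,1]$ in $\Omega_1,\dots,\Omega_k$, then $\cX(U)=W_k$ and $\cX(U\setminus Z_0)=W_{k-1}$. Hence $H_i(W_k,W_{k-1})=0$ for every $k$, and \eqref{W} follows.

Now let $p\ge2$, and take a decomposition \eqref{one}. Let $u$ be the block diagonal sum of $p-1$ copies of the row $(a_kx_k)_k$, and let $v$ be the block diagonal sum of $p-1$ copies of the column $(x_kb_k)_k$. Then $uv=1_{p-1}$. With $m=(p-1)(r+1)$, the matrix
\[
w=\begin{pmatrix}1&0&0\\0&0&u\\0&v&1-vu\end{pmatrix}\in M_{m+1}(A)
\]
satisfies $w^2=1$ and
\[
w\begin{pmatrix}\alpha&\beta&0\\ \xi&\eta&0\\0&0&0\end{pmatrix}w=\begin{pmatrix}\alpha&0&\beta u\\0&0&0\\v\xi&0&v\eta u\end{pmatrix}\quad\forall\begin{pmatrix}\alpha&\beta\\ \xi&\eta\end{pmatrix}\in M_p(A).
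\]
Let the list $\psi_1,\dots,\psi_m$ consist of $p-1$ zero maps followed by $p-1$ copies of $\varphi_1,\dots,\varphi_r$. If $g\in\cF$ satisfies $gf=f$, then $q_{m,g}$ acts as a unit on $wM_p(A)w$. So conjugation by $w$ is an automorphism of $X_{m+1}(A)$ which fixes $X_1(A)$ and carries $X_p(A)$ into $W_m$. By \eqref{W}, the map
\[
H_i\bigl(X_p(A),X_1(A)\bigr)\to H_i\bigl(X_{m+1}(A),X_1(A)\bigr)
\]
becomes zero after composition with an automorphism, and is therefore zero. As $p$ was arbitrary, the direct limit $H_i(X_\infty(A),X_1(A))$ vanishes.
\end{proof}

\section{Examples}\label{s3}

We now describe algebras with property $(\mathrm D_d)$. For $C^*$-algebras, the property can be read off from the irreducible representations.

\begin{example}[Arbitrary Banach algebras]
Every unital Banach algebra has property $(\mathrm D_1)$, as witnessed by $f\mapsto f(1)1$. Thus $H_i(X_\infty(A),X_n(A))=0$ for $i\le n$ without any hypothesis on $A$. This applies, for instance, to the continuous functions on the Hilbert cube, an algebra of infinite stable rank.
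\end{example}

\begin{example}[Full matrix units]
If $A$ contains a system of $d\times d$ matrix units that generates $A$ as an ideal, then evaluation at $1$ shows that $A$ has property $(\mathrm D_d)$. This holds for every $d$ when $A$ is the algebra of bounded operators on a nonzero Banach space containing a complemented copy of its square.
\end{example}

\begin{example}[$C^*$-algebras]
Here no idempotents are needed. The next proposition is essentially known; compare the weak divisibility of Robert and R{\o}rdam \cite{RR}. The maximal ideal argument in its proof is used, with values of polynomials in place of cones, in \cite[Lemma 2.3]{BEPV}.
\end{example}

\begin{proposition}\label{cones}
If a unital $C^*$-algebra $A$ has no irreducible representation of dimension less than $d$, then $A$ has property $(\mathrm D_d)$.
\end{proposition}

\begin{proof}
Otherwise some maximal ideal contains the ranges of all continuous homomorphisms $CM_d\to A$, and so some irreducible representation $\pi$ annihilates them all. Let $H$ be a $d$-dimensional subspace of the space of $\pi$, and let $A_H$ be the $C^*$-algebra of those $a\in A$ for which $H$ reduces $\pi(a)$. By Kadison's transitivity theorem, every self-adjoint operator on $H$ is the restriction of $\pi(a)$ for a self-adjoint $a\in A$. So restriction to $H$ maps $A_H$ onto $M_d(\C)$. The $C^*$-algebra $CM_d$ is projective \cite[Theorem 10.2.1]{Lor}, that is, its $*$-homomorphisms lift along surjections of $C^*$-algebras. Hence evaluation at $1$ lifts to $\varphi\colon CM_d\to A_H$. Then $\pi\varphi\ne0$, a contradiction.
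\end{proof}

\begin{corollary}\label{cstar}
Let $A$ be a unital $C^*$-algebra, let $d\le\infty$ be the least dimension of an irreducible representation of $A$, and let $n\ge1$.
\begin{enumerate}
\item[\rm(i)] If $d=\infty$, then $X_n(A)\to X_\infty(A)$ is a homology isomorphism.
\item[\rm(ii)] If $d<\infty$, then the least $i$ with $H_i(X_\infty(A),X_n(A))\ne0$ is $nd+1$.
\end{enumerate}
\end{corollary}

\begin{proof}
The vanishing follows from Theorem \ref{mt} and Proposition \ref{cones}. For the non-vanishing, apply Example \ref{sharp} below to $M_n(A)$.
\end{proof}

Part (i) covers every simple unital infinite-dimensional $C^*$-algebra. This includes Villadsen's algebras of higher stable rank \cite{Vil} and the algebra of Toms \cite{Tom}, for which \eqref{top} fails.

\section{Algebraic \texorpdfstring{$K$}{K}-theory}\label{s4}

To compare plus constructions we need coefficients in $\Lambda=\Z[K_1(A)]$. Let $\Gamma$ be the image of $\GL_1(A)^0$ in $K_1(A)$. Gaussian elimination near the identity shows that $\Gamma$ is also the image of $\GL_n(A)^0$ for every $n$. A group acts \emph{nilpotently} on a module if a power of its augmentation ideal annihilates the module.

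\begin{lemma}\label{nil}
If $A$ has property $(\mathrm D_d)$ for every $d$, then $\Gamma$ acts nilpotently on $H_i(X_1(A);\Lambda)$ for every $i$.
\end{lemma}

\begin{proof}
Consider a continuous homomorphism $\varphi\colon CM_d\to A$. Its diagonal gives a homomorphism $C(\Sigma)\to A$, where $\Sigma$ is as in the proof of Theorem \ref{mt}. We use the notation of Section \ref{s2} with $R=A$ and $\Omega=\Sigma$. Let $\Gamma_\varphi\subseteq\Gamma$ consist of the classes $[1+b]$, where $1+b\in G(B[D])^0$ and $D\subseteq V_1$ is compact. If $g\in\cF$ equals $1$ near $D$, then
\[
[1+b]=[1+\varphi(g\otimes e_{j1})\,b\,\varphi(g\otimes e_{1j})].
\]
So each element of $\Gamma_\varphi$ has a representative of the same kind supported in any given $V_j$.

We claim that $\Gamma_\varphi$ acts nilpotently on $H_i(\cY(U);\Lambda)$ whenever the open set $U$ contains at least $(i+1)^3$ of the sets $Z_j$. We argue by induction on $i$. Choose disjoint sets $Z'_0,\dots,Z'_i\subseteq U$, each a union of $i+1$ of the $Z_j$. By Lemma \ref{glue}(ii), the homology of $\bigcup_s\cY(U\setminus Z'_s)$ maps onto that of $\cY(U)$ in degree $i$. Let $Q\subseteq H_i(\cY(U);\Lambda)$ be the sum of the images of the modules $H_i(\cY(U\setminus Z'_s);\Lambda)$. The Mayer--Vietoris spectral sequence gives a finite filtration of $H_i(\cY(U);\Lambda)/Q$ whose factors are subquotients of finite sums of modules $H_p(\cY(U');\Lambda)$, where $p<i$ and $U'\supseteq U\setminus\bigcup_sZ'_s$. Each $U'$ contains at least $i^3$ of the $Z_j$, so the induction hypothesis applies to these modules.

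It remains to treat $Q$. Let $K\subseteq U\setminus Z'_s$ be compact, and let $\kappa_1,\dots,\kappa_{i+1}\in\Gamma_\varphi$. Represent the $\kappa_j$ by elements $1+u_j$ supported in distinct components of $Z'_s$. Then $L[K]u_j=0$, and $u_ju_l=0$ for $j\ne l$. Hence the map $\theta_T$ of Lemma \ref{cross} is conjugation by $\prod_{j\in T}(1+u_j)$. By that lemma and Remark \ref{rem}(c), $\prod_j(1-\kappa_j)$ annihilates the image of $H_i(X(L[K]);\Lambda)$ in $H_i(\cY(U);\Lambda)$. The claim follows.

Now take $d=(i+1)^3$ and a decomposition \eqref{one}. By the claim with $U=\Sigma$, each $\Gamma_{\varphi_k}$ acts nilpotently on $H_i(X_1(A);\Lambda)$. Since $\Gamma$ is abelian, it suffices to show that these finitely many subgroups generate it. For $a\in A$ of small norm, put $g_k=1+\sum_{j\le k}aa_jx_j^2b_j$, so that $g_0=1$ and $g_r=1+a$. With $c_k=g_{k-1}^{-1}aa_k$, which is also small, we have
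\[
[g_{k-1}^{-1}g_k]=[1+c_kx_k^2b_k]=[1+x_kb_kc_kx_k]\in\Gamma_{\varphi_k}.
\]
As the elements $1+a$ generate $\GL_1(A)^0$, the proof is complete.
\end{proof}

\begin{corollary}\label{plus}
Let $A$ be a unital complex Banach algebra which has property $(\mathrm D_d)$ for every $d$ and satisfies \eqref{top}. Let $G=\GL_1(A)^\delta$. Then the commutator subgroup $G'$ is perfect, and
\begin{equation}\label{pl}
BG^+\to\bigl(B\GL(A)^\delta\bigr)^+
\end{equation}
is a homotopy equivalence. In particular, \eqref{alg} holds, $K_i(A)\cong\pi_i(BG^+)$ for all $i\ge1$, and $K_2(A)\cong H_2(G')$.
\end{corollary}

\begin{proof}
By Theorem \ref{mt}, $H_*(X_n(A),X_1(A))=0$ for every $n$. The chain complex of this pair with coefficients in $\Lambda$ is free over $\Z[\Gamma]$, and its complex of $\Gamma$-coinvariants is a direct sum of copies of the integral chain complex. So its lowest nonzero homology module, if there were one, would have zero coinvariants. But $\Gamma$ acts nilpotently on this module, by Lemma \ref{nil} applied to $A$ and $M_n(A)$, and a nonzero module with a nilpotent action has nonzero coinvariants. Letting $n\to\infty$, we conclude that
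\[
H_*(X_1(A);\Lambda)\cong H_*(X_\infty(A);\Lambda).
\]

Compare the fibration of Proposition \ref{fib} for $A$ with the direct limit of those for $M_n(A)$. By \eqref{top}, the map of base spaces is a weak equivalence. The Serre spectral sequence with local coefficients therefore gives $H_*(G;\Lambda)\cong H_*(\GL(A)^\delta;\Lambda)$. In degree $0$ this says that $G\to K_1(A)$ is onto. Let $N$ be its kernel, and let $E(A)$ be the elementary subgroup of $\GL(A)^\delta$. By Shapiro's lemma, $N\to E(A)$ is a homology isomorphism. Hence $N$ is perfect, and so $N=G'$. Thus \eqref{pl} is an isomorphism on fundamental groups, and the map $BN^+\to BE(A)^+$ of universal covers is a homology isomorphism. Whitehead's theorem completes the proof.
\end{proof}

For $C^*$-algebras there is a converse. Recall that $A$ is called \emph{$K_1$-injective} if the map in \eqref{top} is injective for $k=0$.

\begin{corollary}\label{iff}
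For a unital $C^*$-algebra $A$ and $G=\GL_1(A)^\delta$, the following conditions are equivalent:
\begin{enumerate}
\item[\rm(i)] $A$ has no nonzero finite-dimensional representations and satisfies \eqref{top};
\item[\rm(ii)] $A$ is $K_1$-injective, $G'$ is perfect, and \eqref{pl} is a homotopy equivalence.
\end{enumerate}
\end{corollary}

\begin{proof}
(i)$\implies$(ii) Combine Proposition \ref{cones} and Corollary \ref{plus}.

(ii)$\implies$(i) Finite-dimensional representations are excluded by Example \ref{sharp}. The inclusion $G\to\GL(A)^\delta$ is a homology isomorphism with coefficients in any $K_1(A)$-module, in particular in $\Z[\pi_0\GL(A)]$. By $K_1$-injectivity and Shapiro's lemma, the map in \eqref{top} is bijective for $k=0$, and $\GL_1(A)^0\to\GL(A)^0$ is a homology isomorphism of discrete groups. In view of Corollary \ref{cstar}, the map between the fibrations for these identity components is a homology isomorphism on fibres and on total spaces. The bases are simply connected. By Zeeman's comparison theorem \cite{Zee}, the map between them is a homology isomorphism, and hence a weak equivalence. This gives \eqref{top} for $k\ge1$.
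\end{proof}

Every unital $\mathcal Z$-stable $C^*$-algebra satisfies (i). Indeed, it contains the simple infinite-dimensional algebra $\mathcal Z$ unitally, and \eqref{top} is Jiang's theorem \cite{Jia,Hua}. So \eqref{alg} and the other conclusions of Corollary \ref{plus} hold for all these algebras, including $\mathcal Z$ itself. They also hold for the irrational rotation algebras, by \cite{Rie}. Further $K$-stable algebras, not all of them $\mathcal Z$-stable, can be found in \cite{EHS}.

We close with the example promised above, which shows that the range in Theorem \ref{mt} cannot be enlarged. It rests on the classical fact that Chern classes vanish above the rank; compare \cite{NS}.

\begin{example}\label{sharp}
Let $A$ be a unital Banach algebra with a unital homomorphism to $M_d(\C)$, and let $k=d+1$. We show that neither of the maps
\[
H_k\bigl(\GL_1(A)^\delta\bigr)\to H_k\bigl(\GL(A)^\delta\bigr),\qquad H_k(X_1(A))\to H_k(X_\infty(A))
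\]
is surjective.

Choose algebraically independent $\lambda_1,\dots,\lambda_k\in\C$ and derivations $\partial_1,\dots,\partial_k$ of the field $\C$ such that $\partial_j\lambda_j=\lambda_j$ and $\partial_j\lambda_l=0$ for $l\ne j$. Then $\alpha_j(g)=(\partial_jg)g^{-1}$ is a $1$-cocycle on $\GL(\C)^\delta$ with values in the finite matrices, on which the group acts by conjugation. Let $P(m_1,\dots,m_k)$ be the coefficient of $t_1\cdots t_k$ in $\det(1+\sum_jt_jm_j)$. This form is multilinear and invariant, and it vanishes on $M_d(\C)$. Let
\[
c\in H^k\bigl(\GL(A)^\delta;\C\bigr)
\]
be the pull-back of $P(\alpha_1\cup\dots\cup\alpha_k)$ along $\GL(A)\to\GL(M_d(\C))=\GL(\C)$. Then $c$ restricts to zero on $\GL_1(A)^\delta$.

Consider the homomorphism $\Z^k\to\GL_k(A)$, $(n_j)\mapsto\diag(\lambda_1^{n_1},\dots,\lambda_k^{n_k})$. It pulls $\alpha_j$ back to $n_jp_j$, where $p_1,\dots,p_k$ are mutually orthogonal diagonal projections of rank $d$. Hence $c$ takes the value $\pm P(p_1,\dots,p_k)=\pm d^k\ne0$ on the fundamental class of $\Z^k$. This settles the first map. The homomorphism factors through the contractible group $\C^k$ by means of the exponential function. So $B\Z^k\to B\GL(A)^\delta$ lifts to $X_\infty(A)$, which settles the second.
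\end{example}

\end{document}
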